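\documentclass[a4paper]{article}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ul}{\mathrm{ul}}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}

\title{KdV flow on uniformly local Sobolev spaces\\
{\large -Sharp regularity via Weyl functions-}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Kotani constructed the KdV flow on potentials which are reflectionless at high energy, and later work has reached all initial data with five bounded derivatives. This paper shows that the solution map has a unique continuous extension to the uniformly local Sobolev space $H^s_{\ul}(\R)$ for every $s>-1$, globally in time, and that continuity fails for $s=-1$. In particular every bounded measurable function is admitted as an initial datum. The proof rests on a maximum principle for the Weyl solutions in the spectral parameter.
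\end{abstract}

\section{Introduction}

For periodic and for decaying initial data the KdV equation
\begin{equation}
\partial_tq=6q\partial_xq-\partial_x^3q \label{kdv}
\end{equation}
is well posed in $H^{-1}$, by Kappeler-Topalov \cite{kt} and Killip-Vi\c{s}an \cite{kv} respectively. Both results depend on conserved quantities, which are infinite for a general bounded function. Following \cite{sw}, Kotani \cite{k1} worked instead with the Weyl functions of $L_q=-\partial_x^2+q$. His Theorem 2 gives the flow on the class $\Q_\infty$ of potentials for which $L_q$ is bounded below and reflectionless at high energy. These potentials are real analytic.

The class has since been enlarged. Kotani \cite{k2} included sufficiently smooth ergodic potentials. Zhang \cite{z} verified the hypothesis of \cite{k2} for every $q\in W^{5,\infty}(\R)$, obtaining global classical solutions, and \cite{kkz} treats smooth data unbounded from below. Wang \cite{w} proved well-posedness in $C_b^\infty(\R)$ and constructed bounded solutions for data in $W^{72,\infty}(\R)$. To our knowledge, global results for rough data which are neither periodic nor decaying all need some structure, such as decay at one end \cite{r}, a regular background perturbed in $H^{-1}(\R)$ \cite{la}, or the law of white noise \cite{kmv}. Chapouto-Killip-Vi\c{s}an \cite{ckv} showed that bounded solutions are unique, but existence for bounded data was left open. The purpose of this paper is to find the exact Sobolev exponent at which the flow can be defined when no structure is assumed.

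Some terminology is needed. Fix an even $\chi\in C_0^\infty((-2,2))$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. The space $H^s_{\ul}$ consists of the real distributions with
\[
\|q\|_{H^s_{\ul}}=\sup_{a\in\R}\|\chi(\cdot-a)q\|_{H^s(\R)}<\infty .
\]
For $N=1,2,4,\dots$ let $\Delta_N$ be the Littlewood-Paley operators, so that $\sum_{N'\le N}\Delta_{N'}$ has the symbol $\chi(\xi/N)$. Set
\[
S_A(q)=\sum_NN^{-4}\int_{|x|\le AN^2}|\Delta_Nq|^2dx,\qquad
\Q=\left\{q\in H^{-1}_{\ul};\ S_A(q)<\infty\text{ for all }A\ge1\right\}.
\]
We say that $q_n\to q$ \emph{in} $\Q$ if $\{q_n\}$ is bounded in $H^{-1}_{\ul}$, $q_n\to q$ in $H^{-1}_{\loc}$, and $S_A(q_n-q)\to0$ for every $A$. The $N$th term of $S_A(q)$ is at most $C_sAN^{-2-2s}\|q\|^2_{H^s_{\ul}}$. Hence
\[
H^s_{\ul}\subset\Q\quad\text{for every }s>-1,
\]
and a bounded sequence in such an $H^s_{\ul}$ converges in $\Q$ as soon as it converges as distributions. By Plancherel's theorem $H^{-1}(\R)$ and $H^{-1}(\R/\mathbb Z)$ are also continuously embedded in $\Q$.

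A real smooth solution of (\ref{kdv}) on $\R^2$ is called \emph{regular} if it is bounded with all its derivatives on each strip $[-T,T]\times\R$. Schwartz functions \cite{ka}, smooth periodic functions and the elements of $\Q_\infty$ (see Remark 4 of \cite{k1}) generate regular solutions. Our main result is

\begin{theorem}
\label{t1}For every $q_0\in\Q$ there exists $q=Kq_0\in L^1_{\loc}(\R;H^{-1}_{\loc}(\R))$ such that $q_n\to q$ in this space for any sequence of regular solutions with $q_n(0)\to q_0$ in $\Q$. Such sequences exist, and $K$ is sequentially continuous on $\Q$. In particular this applies to every $q_0\in H^s_{\ul}$ with $s>-1$.
\end{theorem}

Thus $Kq_0$ is a solution in the sense used in \cite{kt}, \cite{kv}: it is the unique limit of smooth solutions. The next theorem describes it at every time, and shows how the initial value is attained.

\begin{theorem}
\label{t2}In Theorem \ref{t1} take $\kappa>0$ such that $L_{q_n(0)}+\kappa^2\ge2$ for all $n$, and let $g_n(t,x)$ be the diagonal of the kernel of $(L_{q_n(t)}+\kappa^2)^{-1}$. Then the measures $dx/(2g_n(t,x))$ converge vaguely, locally uniformly in $t\in\R$, to a vaguely continuous family $w(t)$ depending only on $q_0$ and $\kappa$. For almost every $t$, and for $t=0$ with $q(0)=q_0$, the measure $w(t)$ has a positive density in $H^1_{\loc}$ and
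\begin{equation}
q=w^2-\kappa^2+\ell'+\ell^2,\qquad\ell=-\frac{w'}{2w}. \label{rec}
\end{equation}
\end{theorem}

The range $s>-1$ cannot be enlarged, even if the data converge in norm.

\begin{theorem}
\label{t3}Let $q_*$ be a non-zero Schwartz solution of (\ref{kdv}). There exist Schwartz solutions $q_n$ such that $\|q_n(0)-q_*(0)\|_{H^{-1}_{\ul}}\to0$, while for each $t>0$ no subsequence of $q_n(t)$ converges to $q_*(t)$ in $H^{-1}_{\loc}$.
\end{theorem}

\begin{remark}
(i) $K$ extends the flow $K(e^{-4tz^3})$ of \cite{k1} and the flows of \cite{kt}, \cite{kv}. The class $\Q$ contains $L^\infty(\R)$ and all measures whose total variation on unit intervals is bounded.\newline
(ii) $K$ commutes with translations. Hence, if $a\mapsto q_0(\cdot+a)$ is almost periodic in $H^s_{\ul}$ for some $s>-1$, as it is for every Bohr or Stepanov almost periodic $q_0$, then $a\mapsto(Kq_0)(\cdot,\cdot+a)$ is almost periodic in $L^1_{\loc}(\R;H^{-1}_{\loc})$. In the uniform norm almost periodicity can be lost \cite{ckv}.\newline
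(iii) We do not assert that $q(t)\in H^{-1}_{\loc}$ for every $t$, or that $q^2$ is locally integrable. Already for the Airy equation bounded data can produce an infinite concentration of $L^2$ norm \cite{ckv}. The higher equations of the hierarchy, which \cite{k1} also covers on $\Q_\infty$, are not treated here.
\end{remark}

The method is as follows. Let $\psi_\pm(t,x;z)$ be the Weyl solutions at the energy $-z^2$, evolved by the Lax pair, and let $H=\frac12\log(\psi_-/\psi_+)$. For $q=0$ this is the phase $xz-4tz^3$. In \S3 we show that, for any two points $P,Q$ of space-time, the positive part of $\re(H(P)-H(Q))$ extends across the spectrum as a subharmonic function of $z$, up to a logarithmic error which does not depend on the solution. Waves of frequency $N$ have speed of order $N^2$, so for $|z|\approx N$ we take $Q=(0,\pm AN^2)$. The maximum principle then bounds $H(P)$ by the initial data (\S4, \S5), although no norm of $q(t)$ is under control. The same construction shows that the limit of $H$ is unique, and a local smoothing estimate brings us back to $q$ (\S6).

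Several ingredients are borrowed. The conservation law for $1/(2g)$, $g$ being the diagonal Green function, was made a tool for rough solutions in \cite{kv}. The factorization $q=r'+r^2$ is the Miura map (see \cite{kpst}). Local smoothing goes back to \cite{ka}, and was combined with the Miura map in \cite{bk}. The entire function of \S3 is of the kind used in de Branges' ordering theorem \cite{db} and in Bennewitz's proof of the local Borg-Marchenko theorem \cite{be}.

We use the following notation. A prime on a function is $\partial_x$, $P=(t,x)$, $O=(0,0)$, and
\[
\left\{
\begin{array}{l}
\HH=\{z=y+ik;\ y>0\},\qquad E=-z^2,\qquad\Lambda(z)=(1+|z|^2)/y\ge2,\smallskip\\
\PP[\sigma](z)=\dfrac1\pi\displaystyle\int_\R\frac{y\,\sigma(d\xi)}{y^2+(k-\xi)^2},\qquad J_N=\{k\in\R;\ N/2<|k|<2N\}.
\end{array}\right.
\]
The letter $\kappa$ is a real value of $z$, $N$ is always dyadic, and a \emph{ray} is a half line in $\HH$ starting at $0$. Standard facts on $\HH$ are collected in \S\ref{app2}.

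\section{Weyl solutions and the phase function}

If $\|q\|_{H^{-1}_{\ul}}\le M$, then multiplication by $q$ is bounded from $H^1$ to $H^{-1}$ and
\begin{equation}
\Big|\int q\zeta^2dx\Big|\le\frac12\|\zeta'\|^2_{L^2}+C\|\zeta\|^2_{L^2},\qquad\zeta\in H^1(\R). \label{form}
\end{equation}
So $L_q$ is bounded below in terms of $M$. The Galilean transformation $q(t,x)\mapsto q(t,x+6ct)+c$ preserves (\ref{kdv}) and all the notions of convergence above. We therefore assume from now on that \emph{every regular solution satisfies}
\[
L_{q(0)}\ge1,\qquad\|q(0)\|_{H^{-1}_{\ul}}\le M .
\]
Taking $c=\kappa^2-1$ reduces Theorem \ref{t2} to $\kappa=1$. Unless otherwise stated, constants $C$ depend only on $M$.

For a regular solution the equations
\begin{equation}
-\psi''+q\psi=E\psi,\qquad\partial_t\psi=(2q+4E)\psi'-q'\psi \label{lax}
\end{equation}
are compatible, and Wronskians of their solutions are constant in $(t,x)$. The resulting equation in $t$ for $(\psi,\psi')$ has coefficients bounded in $x$. Hence the decay of solutions at $\pm\infty$ and the exponential decay of the Green function persist in time. In particular $L_{q(t)}\ge1$ for all $t$.

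For $z\in\HH\cup\{0\}$ let $\psi_\pm(P;z)$ be the solutions of (\ref{lax}) which decay at $\pm\infty$ and equal $1$ at $O$. They have no zeros. Set
\[
p_\pm=\frac{\psi_\pm'}{\psi_\pm},\qquad g=\frac1{p_--p_+},\qquad w=\frac1{2g},\qquad r=p_-|_{z=0}.
\]
Then $g$ is the diagonal Green function, $p_\pm'+p_\pm^2=q+z^2$ and $q=r'+r^2$. The \emph{phase function} $H=\frac12\log(\psi_-/\psi_+)$, $H(O)=0$, satisfies
\begin{equation}
H'=w,\qquad\partial_tH=2(q-2z^2)w. \label{dH}
\end{equation}
We compare it with the free phase by setting
\[
\theta(P;z)=xz-4tz^3,\qquad\mu(P;z)=\re\left(H(P;z)-\theta(P;z)\right).
\]

\begin{lemma}
\label{l1}For $P$ in a bounded set, $\mu(P;z)$ is bounded and Lipschitz in $P$, uniformly in $\re z\ge1$. The constants here depend on the solution.
\end{lemma}

\begin{proof}
Set $(R_zv)(x)=\int_0^\infty e^{-2zs}v(x-s)ds$. The function $q/(2z)-q'/(4z^2)$ solves $\eta=R_z(q-\eta^2)$ up to $O(|z|^{-2})$, uniformly for $y\ge1$. For large $|z|$ the contraction principle in $L^\infty$ gives an exact solution $\eta=q/(2z)+O(|z|^{-2})$. Then $\exp\int(z+\eta)dx$ solves the first equation of (\ref{lax}) and decays at $-\infty$, so $p_-=z+\eta$. The same argument applies to $p_+$, and $w=z+q/(2z)+O(|z|^{-2})$. By (\ref{dH}) both derivatives of $H-\theta$ are bounded.
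\end{proof}

As functions of $E$, $\pm p_\pm$ are Herglotz functions holomorphic off $[1,\infty)$. The representation of $-p_-$ gives, with a positive measure $\rho_-$,
\[
U\equiv\frac{p_--r}{z}=\int_{[1,\infty)}\frac{z}{\lambda+z^2}\frac{\rho_-(d\lambda)}{\lambda},
\]
so $\re U>0$ on $\HH$. The Riccati equations and $p_+(\kappa)\le p_+(0)<r$ yield
\begin{equation}
U'=z(1-U^2)-2rU,\qquad\text{and}\qquad0<\kappa U\le2w\ \text{ for }z=\kappa>0. \label{U}
\end{equation}
We normalize the Weyl functions so that they are stable in $H^{-1}$:
\[
m_\pm=\pm(p_\pm(O)-r(O)),\qquad W=-(m_++m_-)=1/g(O).
\]

\begin{lemma}
\label{l2}(i) $\|r(0,\cdot)\|_{L^2_{\ul}}\le C$ and $C^{-1}\le g(0,x;1)\le C$.\newline
(ii) If $q_n(0)\to q_0$ in $H^{-1}_{\loc}$, then $m_{\pm,n}$ converge locally uniformly on $\HH$. The limits depend only on $q_0$, and their sum has no zeros.
\end{lemma}

\begin{proof}
For $\zeta\in C_0^\infty$ we have
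\begin{equation}
\int\zeta^2p_\pm^2dx=\int\zeta^2(q+\kappa^2)dx+2\int\zeta\zeta'p_\pm dx\qquad(z=\kappa\ge0), \label{ric}
\end{equation}
which gives the bound on $r$. By (\ref{form}) and $L_{q(0)}\ge1$, the form of $L_{q(0)}$ is equivalent to the square of the $H^1$ norm, with constants depending on $M$. This gives the bounds on $g$.

For every $\zeta\in H^1$ we have $q_n(0)\zeta\to q_0\zeta$ in $H^{-1}$. By the resolvent identity $(L_{q_n(0)}+\kappa^2)^{-1}\delta_0\to(L_{q_0}+\kappa^2)^{-1}\delta_0$ in $H^1$ for $\kappa\ge0$. Hence $g_n(O;\kappa)$ and
\[
U_n(O;\kappa)=\kappa\int_{-\infty}^0\psi_{-,n}(0,x;\kappa)\psi_{-,n}(0,x;0)dx
\]
have positive limits determined by $q_0$ when $\kappa>0$. The functions $zg_n$ and $U_n$ have positive real parts, so Vitali's theorem proves (ii).
\end{proof}

The potential is recovered from $w$ by a local argument.

\begin{lemma}
\label{l3}Let $q_n$ be regular solutions, and suppose $q_n(t_n)\to q$ in $H^{-1}_{\loc}$ for some times $t_n$. Then, for $\kappa>0$, a subsequence of $w_n(t_n,\cdot;\kappa)$ converges locally uniformly to a positive $w\in H^1_{\loc}$ satisfying (\ref{rec}).
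\end{lemma}

\begin{proof}
By (\ref{ric}) the functions $p_{\pm,n}$ and $r_n$ are bounded in $L^2_{\loc}$. Suitable primitives of $q_n(t_n)$ converge in $L^2_{\loc}$, and by the Riccati equations they differ from $p_{\pm,n}$ by bounded sequences in $W^{1,1}_{\loc}$. So along a subsequence $p_{\pm,n}$ converge in $L^2_{\loc}$, and so do $w_n=(p_{-,n}-p_{+,n})/2$ and $\ell_n=(p_{-,n}+p_{+,n})/2$. The difference and the sum of the Riccati equations are
\[
w_n'=-2\ell_nw_n,\qquad\ell_n'+\ell_n^2+w_n^2=q_n(t_n)+\kappa^2 .
\]
By the first, $w_n$ converges locally uniformly, and the limit $w\in H^1_{\loc}$ is either positive or identically zero. If it were zero, then $U_n\to0$ locally uniformly by the inequality in (\ref{U}), and the equation there would give $0=\kappa$. The second identity now gives (\ref{rec}).
\end{proof}

\section{Admissible vectors}

In this section we compare the phase functions at two points. The points may later belong to different limits of solutions, so we isolate the properties which are used.

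Fix Herglotz functions $m_\pm(E)$, holomorphic off $[0,\infty)$, such that $W=-(m_++m_-)$ has no zeros there. Let $\varphi={}^t(\varphi_1,\varphi_2)$ be a pair of real entire functions of $E$ of finite order, and set
\[
\psi_\pm[\varphi]=\varphi_1\pm m_\pm\varphi_2,\qquad g_\varphi=\frac{\psi_+[\varphi]\psi_-[\varphi]}{W},\qquad h_\varphi=\frac12\log\left|\frac{\psi_-[\varphi]}{\psi_+[\varphi]}\right|.
\]
We call $\varphi$ \emph{admissible} if
\begin{equation}
g_\varphi(z)=b+\int_{[0,\infty)}\frac{\rho_\varphi(d\lambda)}{\lambda+z^2}\not\equiv0\qquad\text{with }b\ge0,\ \rho_\varphi\ge0. \label{st}
\end{equation}
Then $\re(zg_\varphi)>0$, so $h_\varphi$ is harmonic on $\HH$.

For a regular solution let $\varphi(P)$ consist of the solutions of (\ref{lax}) with $\varphi(O)={}^t(1,0)$ and $\varphi'(O)={}^t(r(O),1)$. This vector is admissible, with $g_{\varphi(P)}=g(P)$ and $h_{\varphi(P)}=\re H(P)$.

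\begin{proposition}
\label{p1}Let $\varphi,\widetilde\varphi$ be admissible and $h=h_\varphi-h_{\widetilde\varphi}$.\newline
(i) There exist a real entire function $\Phi(E)$ of finite order and a harmonic function $\omega$ on $\HH$ such that $0\le\omega\le12\log\Lambda$ and
\begin{equation}
\left|\max(h(z),0)-\log^+|z\Phi(-z^2)|\right|\le\omega(z). \label{key}
\end{equation}
(ii) If $h(z)=-\delta y+o(|z|)$ on every ray for some $\delta>0$, then $h\le\omega$ on $\HH$, and $h(\kappa)\le0$ for all $\kappa>0$.
\end{proposition}

\begin{proof}
Multiplying by constants we may assume $g_\varphi(1)=g_{\widetilde\varphi}(1)=1$. The Weyl matrix
\[
\mathcal M=\frac1W\begin{pmatrix}1&(m_+-m_-)/2\\(m_+-m_-)/2&-m_+m_-\end{pmatrix}
\]
is a matrix Herglotz function of $E$. Let $\Sigma\ge0$ be its measure, which is carried by $[0,\infty)$. Since $g_\varphi={}^t\varphi\mathcal M\varphi$, Stieltjes inversion gives $\rho_\varphi={}^t\varphi\Sigma\varphi$. By the Schwarz inequality the real measure $\nu={}^t\varphi\Sigma\widetilde\varphi$ satisfies
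\begin{equation}
\int\frac{|\nu|(d\lambda)}{\lambda+\kappa^2}\le\sqrt{g_\varphi(\kappa)g_{\widetilde\varphi}(\kappa)},\qquad\kappa>0. \label{cs}
\end{equation}
Consider
\[
G=\frac{\psi_-[\varphi]\psi_+[\widetilde\varphi]}{W}={}^t\varphi\mathcal M\widetilde\varphi-\frac12(\varphi_1\widetilde\varphi_2-\varphi_2\widetilde\varphi_1),\qquad|G|=|g_\varphi g_{\widetilde\varphi}|^{1/2}e^h,
\]
and define
\[
\Phi(E)=G-\int\frac{\nu(d\lambda)}{\lambda-E}.
\]
On any disc, $\mathcal M$ is the sum of a holomorphic function and the Cauchy transform of a compactly supported part of $\Sigma$. Difference quotients of entire functions are entire, so $\Phi$ is entire. Herglotz functions are $O((1+|E|^2)/|\im E|)$. Hence $\log^+|\Phi|$ is bounded by a polynomial in $|E|$ plus $\log^+(1/|\im E|)$, and the mean value inequality on unit discs shows that $\Phi$ has finite order.

Let $\nu=\nu_1-\nu_2$ be the Jordan decomposition, and set
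\[
F_j=\int\frac{z\,\nu_j(d\lambda)}{\lambda+z^2}\ \ (j=1,2),\quad F_3=zg_\varphi,\quad F_4=zg_{\widetilde\varphi},\quad F_5=\frac1{F_3},\quad F_6=\frac1{F_4}.
\]
Each $F_j$ has non-negative real part and $0\le F_j(1)\le1$, so $|F_j|\le\Lambda$ by (\ref{har}). Therefore
\[
\omega=\log3+\sum_{j=1}^6\log|1+F_j|
\]
is harmonic and lies between $0$ and $12\log\Lambda$. We have $z\Phi=zG-F_1+F_2$, $|zG|=|F_3F_4|^{1/2}e^h$ and $|1+F_j|\ge\max(1,|F_j|)$. These give $|z\Phi|\le e^\omega\max(1,e^h)$ and $e^h\le e^\omega\max(1,|z\Phi|)$, which is (\ref{key}).

Under the assumption of (ii), $G\to0$ on every ray. Thus $\Phi(E)\to0$ as $E\to\infty$ with any fixed argument in $(0,2\pi)$. The Phragm\'en-Lindel\"of principle in sufficiently narrow sectors shows that $\Phi$ is bounded, hence $\Phi=0$. Now (\ref{key}) gives $h\le\omega$, and (\ref{cs}) gives $h(\kappa)\le0$.
\end{proof}

Part (i) allows us to carry a bound on a vertical line down to the spectrum.

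\begin{corollary}
\label{c1}For $Y\ge1$ and $0<y\le Y/2$ it holds with an absolute constant $C$ that
\[
h(y+ik)\le\omega(y+ik)+C\log(1+Y+|k|)+\frac CY\int_\R e^{-|k-\xi|/Y}\max(h(Y+i\xi),0)\,d\xi .
\]
\end{corollary}

\begin{proof}
The function $\log^+|z\Phi(-z^2)|$ is subharmonic on $\mathbb C$, has polynomial growth, and is invariant under $z\mapsto-\overline z$. It is therefore bounded by its Poisson integral in the strip $|\re z|<Y$. For $|y|\le Y/2$ the Poisson kernel of the strip is at most $CY^{-1}e^{-|k-\xi|/Y}$. Apply (\ref{key}) at $y+ik$ and on the line $\re z=Y$.
\end{proof}

\section{Phase function at the initial time}

In this section $t=0$. For $|X|\ge1$ let $I_X$ be the interval between $0$ and $X$, and set
\[
\gamma_X(z)=\re\int_{I_X}w\,dx=\operatorname{sgn}(X)\re H(0,X;z).
\]
By Lemma \ref{l1}, part (ii) of Proposition \ref{p1} applies to the two ends of $I_X$. It shows that $\gamma_X+\omega_X\ge0$ for a harmonic $\omega_X$ with $0\le\omega_X\le12\log\Lambda$. Hence there is a positive measure $\sigma_X$ such that
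\begin{equation}
\gamma_X+\omega_X=|X|y+\PP[\sigma_X]. \label{sig}
\end{equation}
We estimate $\sigma_X$ far from the spectrum, where the Riccati equation is almost linear.

\begin{lemma}
\label{l4}There is $y_0=y_0(M)\ge2$ such that for $y\ge y_0$ we have $\re U\ge1/2$ and
\begin{equation}
\Big|\PP[\sigma_X](z)-2y\int_{I_X}|R_zr|^2dx\Big|\le C\left(|X|y^{-2}+\log\Lambda\right). \label{lin}
\end{equation}
Consequently, for $y,N\ge y_0$,
\begin{equation}
\PP[\sigma_X](z)\le C\left(|X|/y+\log\Lambda\right),\qquad\sigma_X((-2N,2N))\le C(|X|+N\log N). \label{tot}
\end{equation}
\end{lemma}

\begin{proof}
Set $f=(1-U)/(1+U)$, so that $|f|<1$. By (\ref{U}) we have $f'=-2zf+r(1-f^2)$, that is $f=R_z(r(1-f^2))$. For $y\ge1$
\[
\|R_zv\|_{L^\infty}\le Cy^{-1/2}\|v\|_{L^2_{\ul}},\qquad\|R_zv\|_{L^2_{\ul}}\le Cy^{-1}\|v\|_{L^2_{\ul}}.
\]
Hence Lemma \ref{l2} gives
\begin{equation}
\|f\|_{L^\infty}\le Cy^{-1/2},\qquad\|f\|_{L^2_{\ul}}\le Cy^{-1},\qquad\|f-R_zr\|_{L^2_{\ul}}\le Cy^{-2}. \label{f}
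\end{equation}
Choose $y_0$ so that $|f|\le1/3$ for $y\ge y_0$. Then $1/2\le\re U\le2$. From $p_-=r+zU$ and (\ref{U}) we obtain
\[
\left(\log(|\psi_-|^2\re U)\right)'=y\frac{1+|U|^2}{\re U}=2y+\frac{4y|f|^2}{1-|f|^2}.
\]
Here $|\psi_-|^2=|Wg|e^{2\re H}$. By (\ref{har}) and Lemma \ref{l2}, the values of $\log|g|$ at the two ends of $I_X$ differ by at most $C\log\Lambda$. Integration over $I_X$ therefore gives
\[
\gamma_X=|X|y+2y\int_{I_X}\frac{|f|^2}{1-|f|^2}dx+O(\log\Lambda),
\]
and (\ref{lin}) follows from (\ref{f}). The first bound of (\ref{tot}) is a consequence, and the second follows from it at $z=N$ and (\ref{mass}).
\end{proof}

\begin{lemma}
\label{l5}If $A\ge1$, $N\ge2y_0^2$ and $1\le|X|\le AN^2$, then
\[
\sigma_X(J_N)\le CN^2\left(\tau_N+AN^{-1/3}\right),\qquad\tau_N=\sum_{N/4\le N'\le16N}N'^{-4}\int_{|x|\le32AN'^2}|\Delta_{N'}q|^2dx.
\]
\end{lemma}

\begin{proof}
Take $y=N^{2/3}$. Since $y\le N$, we have $\sigma_X(J_N)\le C\int_{J_N}\PP[\sigma_X](y+ik)dk$. The error in (\ref{lin}) contributes at most $CAN^{5/3}$. Write $r=r_1+r_2$ with $r_1=\sum_{N/4\le N'\le16N}\Delta_{N'}r$.

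The symbol of $R_z$ is $(2z+i\xi)^{-1}$, and $r_2$ has no frequencies in $N/4<|\xi|<16N$. So for $k\in J_N$ the map $r\mapsto R_zr_2$ has a symbol $N^{-1}b(\xi/N)$ with $b$ bounded in $H^1(\R)$. Its kernel has $L^1$ norm at most $C/N$. Hence
\[
y\int_{J_N}\int_{I_X}|R_zr_2|^2dx\,dk\le C|X|y/N\le CAN^{5/3}.
\]
For $r_1$, Plancherel's theorem in $k$ gives
\begin{align*}
y\int_\R\int_{I_X}|R_zr_1|^2dx\,dk&=\pi y\int_{I_X}\int_0^\infty e^{-4ys}|r_1(x-s)|^2ds\,dx\\
&\le C\int_{|x|\le|X|+1}|r_1|^2dx+C|X|e^{-4y}.
\end{align*}
Finally $\Delta_{N'}r=\partial_x^{-1}\Delta_{N'}q-\partial_x^{-1}\Delta_{N'}(r^2)$. As $r^2$ is bounded in $L^1_{\ul}$, the last term is $O(N^{-1/2})$ in $L^2_{\ul}$. The other term is the convolution of $\Delta_{N'}q$ with $\phi(N'\cdot)$ for a fixed Schwartz function $\phi$. Thus
\[
\int_{|x|\le|X|+1}|\Delta_{N'}r|^2dx\le CN^{-2}\int_{|x|\le|X|+2}|\Delta_{N'}q|^2dx+C|X|/N,
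\]
and $|X|+2\le32AN'^2$ completes the proof.
\end{proof}

\section{A priori estimate}

In this section we bound the phase function at any time by the measures $\sigma_X$.

\begin{proposition}
\label{p2}Let $T\ge1$, $A=256T$ and $S_{32A}(q(0))\le S$. There is $N_0=N_0(M,T,S)$ such that for each $P\in[-T,T]^2$
\[
|\mu(P;z)|\le\PP[\beta](z)\quad\text{on }\HH,\qquad\beta=\sum_{N\ge N_0}\beta_N,
\]
with positive measures $\beta_N$ as follows. The measure $\beta_{N_0}$ is carried by $(-2N_0,2N_0)$ and has mass at most $CAN_0^2$. For $N>N_0$, $\beta_N$ is carried by $J_N$ and has mass at most $CN^2(\tau_N+AN^{-1/3})$.
\end{proposition}

\begin{proof}
We shall choose $Y=Y(M)\ge1$, and then a large $N_0\ge\max(Y,2y_0^2)$. Suppose for the moment that
\begin{equation}
|\mu(P;Y+ik)|\le TY(N_0^2+k^2)\qquad\text{for all }k\in\R. \label{boot}
\end{equation}
We show that the conclusion then holds at $P$, and that (\ref{boot}) improves by the factor $1/2$.

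Since $|\re\theta(P;Y+ik)|\le TY(1+4Y^2+12k^2)$, we have $|\re H(P;Y+ik)|\le13TY(N_0^2+k^2)$. For $N\ge N_0$ set $X=AN^2$ and
\[
h^\pm=\pm\re H(P)-\gamma_{\pm X}.
\]
Both functions are of the form treated in Proposition \ref{p1}; let $\omega^\pm$ be the corresponding errors. By (\ref{sig}), $\gamma_{\pm X}\ge Xy-12\log\Lambda$. As $13\cdot17\le256$,
\[
h^\pm(Y+i\xi)\le12\log\Lambda(Y+i\xi)+\left\{\begin{array}{ll}0&\text{if }|\xi|\le4N\\26TY\xi^2&\text{if }|\xi|>4N\end{array}\right..
\]
Apply Corollary \ref{c1} with $|k|\le2N$. If $N_0$ is large in terms of $T$ and $Y$, the term $26TY\xi^2$ contributes at most $1$. Thus $h^\pm\le\omega^\pm+C\log N$ for $y\le Y/2$, with an absolute $C$. Using (\ref{sig}) again we obtain
\begin{equation}
|\mu(P;z)|\le v_N(z)+O(y)\qquad\text{as }y\to0,\ |k|\le2N, \label{bd}
\end{equation}
where $v_N$ is the positive harmonic function
\[
v_N=\PP[\sigma_X+\sigma_{-X}]+\omega^++\omega^-+C\log N .
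\]

Let $\beta_N$ be the boundary measure of $v_N$ restricted to $J_N$, or to $(-2N_0,2N_0)$ if $N=N_0$. By (\ref{mass}) the last three terms of $v_N$ contribute a mass at most $CN\log N$. So (\ref{tot}) gives $\beta_N(\R)\le CAN^2$ for all $N\ge N_0$, and Lemma \ref{l5} gives the stated bound for $N>N_0$. In particular $\sum N^{-2}\beta_N(\R)\le C(S+A)$.

The open sets carrying the $\beta_N$ cover $\R$, and $v_N-\PP[\beta_N]\to0$ at each point of the $N$th set. By (\ref{bd}), the subharmonic function $|\mu|-\PP[\beta]$ has upper limit at most $0$ at every point of $i\R$. It satisfies the growth conditions of Lemma \ref{l9}, by Lemma \ref{l1} and by (\ref{key}) for the points $P$ and $O$ in both orders. Hence $|\mu|\le\PP[\beta]$ on $\HH$.

Separating the terms with $N\le4\max(N_0,|k|)$ from the others, we find with $C_1=C_1(M)\ge1$
\[
\PP[\beta](Y+ik)\le C_1A\frac{N_0^2+k^2}{Y}+C_1Y(S+A).
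\]
This is at most $\frac12TY(N_0^2+k^2)$ if $Y^2=1024C_1$ and $N_0^2\ge4C_1(S+A)$.

It remains to remove the assumption (\ref{boot}). By Lemma \ref{l1} the function
\[
[0,1]\ni a\mapsto\sup_k\frac{|\mu(aP;Y+ik)|}{TY(N_0^2+k^2)}
\]
is continuous. It vanishes at $0$, and we have shown that it omits $(1/2,1]$. So (\ref{boot}) holds.
\end{proof}

\begin{corollary}
\label{c2}Let $q_n$ be regular solutions with $\sup_nS_A(q_n(0))<\infty$ for every $A$. Then $|\mu_n(P;z)|\le\PP[\beta](z)$ with $\PP[\beta](1)\le B$, where $\beta$ depends on $n$ and $P$, but $B$ is uniform in $n$ and locally uniform in $P$. If $q_n(0)$ converges in $\Q$, then $\mu_n(P;z)=o(|z|)$ on every ray with the same uniformity.
\end{corollary}

\begin{proof}
The first assertion is immediate. On a fixed ray, $\PP[\beta](z)/y$ is bounded by a constant times
\[
\frac{AN_0^2}{|z|^2}+\sum_{N>N_0}\frac{N^2}{|z|^2+N^2}\left(\tau_N+AN^{-1/3}\right).
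\]
If the data converge in $\Q$, then the tails of $\sum\tau_N$ are small uniformly in $n$.
\end{proof}

\section{KdV flow}

\subsection{Limits of the phase function}

\begin{lemma}
\label{l6}Let $q_n$ be regular solutions such that $q_n(0)\to q_0$ in $H^{-1}_{\loc}$ and $\sup_nS_A(q_n(0))<\infty$ for every $A$. Let $P_n\to P$. Then a subsequence of $\re H_n(P_n)$ converges on $\HH$ to $h_\varphi$, where $\varphi$ is admissible for the limits $m_\pm$ of Lemma \ref{l2}. For some $a\in\R$
\[
h_\varphi(z)=\re\theta(P;z)+ay+o(|z|)\qquad\text{on every ray}.
\]
If $q_n(0)\to q_0$ in $\Q$, then $a=0$.
\end{lemma}

\begin{proof}
Set $\varphi^{(n)}=\varphi_n(P_n)/\sqrt{g_n(P_n;1)}$, and let $V_n=\PP[\beta]$ be the majorant of Corollary \ref{c2}. For any admissible vector
\[
|\psi_\pm[\varphi]|=|Wg_\varphi|^{1/2}e^{\mp h_\varphi},\qquad\varphi_2=\frac{\psi_-[\varphi]-\psi_+[\varphi]}{W},\qquad\varphi_1=\psi_-[\varphi]+m_-\varphi_2 .
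\]
Apply (\ref{har}) to $zg_{\varphi^{(n)}}$, $(z/W_n)^{\pm1}$ and $-m_{-,n}/z$, whose values at $1$ are bounded, and note $|z|^{\pm1}\le\Lambda$. This gives
\[
\log^+\|\varphi^{(n)}(-z^2)\|\le|\re\theta(P_n;z)|+V_n(z)+C\log\Lambda(z),
\]
with $C$ independent of $n$. The left side is subharmonic and even in $z\in\mathbb C$. Since
\[
\int_\R\frac{V_n(y+ik)}{1+k^2}dk=\pi V_n(1+y)\le\pi B\Lambda(1+y),
\]
its mean over the unit disc centered at $z$ is $O((1+|z|)^3)$, uniformly in $n$. Hence a subsequence of $\varphi^{(n)}$ converges to a real entire $\varphi$ of finite order. The functions (\ref{st}) with value $1$ at $z=1$ correspond to probability measures on $[0,\infty]$, so they form a compact set. Thus $\varphi$ is admissible, and $\re H_n(P_n)\to h_\varphi$.

We may also assume that $V_n$ converges to a harmonic $V$. Then $V\pm(h_\varphi-\re\theta(P))$ are non-negative harmonic functions, and the asymptotics follows from \S\ref{app2}. The last assertion is due to Corollary \ref{c2}.
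\end{proof}

\begin{proposition}
\label{p3}If $q_n(0)\to q_0$ in $\Q$, then the measures $w_n(t,x;1)dx$ converge vaguely, locally uniformly in $t$, to a vaguely continuous family $w(t)$.
\end{proposition}

\begin{proof}
Let $n_j,n_j'\to\infty$, $t_j\to t$, $x\in\R$ and $\delta>0$. Apply Lemma \ref{l6} to $q_{n_j}$ at $(t_j,x)$ and to $q_{n_j'}$ at $(t_j,x+\delta)$. The two limits are admissible for the same $m_\pm$, and they satisfy the assumption of (ii) of Proposition \ref{p1}. This applies to every subsequence, so
\[
\limsup_{j\to\infty}\left(H_{n_j}(t_j,x;1)-H_{n_j'}(t_j,x+\delta;1)\right)\le0 .
\]
The functions $H_n(\cdot;1)$ are locally uniformly bounded by Corollary \ref{c2}. For $0\le\zeta\in C_0^\infty$ set $I_n(t)=\int\zeta H_n(t,x;1)dx$. By Fatou's lemma $\limsup(I_{n_j}(t_j)-I_{n_j'}(t_j))$ is at most a constant times $\delta$. Letting $\delta\to0$ and exchanging the two sequences, we see that the difference tends to $0$. Hence the continuous functions $I_n$ converge locally uniformly. By linearity this is true for every $\zeta\in C_0^\infty$. Since $w_n=H_n'>0$, the assertion follows.
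\end{proof}

\subsection{Local smoothing}

To pass from $w$ to $q$ we use a second conservation law. For $z=\kappa>0$ set
\[
u=\log U,\qquad D=\kappa\cosh u,\qquad Z=\kappa\sinh u,\qquad\Theta=H+\tfrac12\log(\kappa gU).
\]
The calculation in \S\ref{app1} shows that $r=-Z-u'/2$ and
\begin{equation}
\partial_t(\Theta-\theta)=2(D-\kappa)^2(D+2\kappa)+\tfrac32Du'^2-D''. \label{cons}
\end{equation}

\begin{lemma}
\label{l7}Suppose $q_n(0)$ converges in $\Q$, and let $T>0$.\newline
(i) For $\zeta\in C_0^\infty$ the functions $\|\zeta q_n(t)\|_{H^{-1}}$ are uniformly integrable on $[-T,T]$.\newline
(ii) For $\epsilon>0$ there is a compact set $\mathcal K\subset H^{-1}_{\loc}$ such that $\{t\in[-T,T];\ q_n(t)\notin\mathcal K\}$ has measure at most $\epsilon$ for every $n$.
\end{lemma}

\begin{proof}
By the symmetry $q(t,x)\mapsto q(-t,-x)$ it suffices to consider $[0,T]$. Here constants may depend on $T$ and on the integer $j$ below, but not on $n$ or $\kappa$. Let $\kappa\ge y_0$. By (\ref{U}) we have $\Theta\le H$ everywhere. At $t=0$, Lemmas \ref{l2}, \ref{l4} and (\ref{har}) give $\Theta\ge H-C\log\kappa$.

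Multiply (\ref{cons}) by $\zeta_j=\chi(x/j)^4$ and integrate over $[0,T]\times\R$. The last term becomes $-\iint\zeta_j''(D-\kappa)$, and
\[
|\zeta_j''|(D-\kappa)\le\kappa\zeta_j(D-\kappa)^2+C/\kappa .
\]
Therefore, with $\Omega_j=[0,T]\times[-j,j]$,
\[
\iint_{\Omega_j}\left((D-\kappa)^2(D+2\kappa)+Du'^2\right)dx\,dt\le C\Big(\sup_{P\in\Omega_{2j}}|\mu_n(P;\kappa)|+\log\kappa\Big).
\]
By Corollary \ref{c2} the right side is $o(\kappa)$, uniformly in $n$. As $D\ge\kappa$, we conclude that $\sup_n\|u_n'\|_{L^2(\Omega_j)}\to0$ as $\kappa\to\infty$. For fixed $\kappa$, the inequalities $|Z|\le D$ and $|Z'|=D|u'|\le D+Du'^2$ show that $Z_n$ is bounded in $L^3(\Omega_j)$ and $Z_n'$ in $L^1(\Omega_j)$.

Since $r_n=-Z_n-u_n'/2$ for every $\kappa$, the functions $r_n^2$ are uniformly integrable on $\Omega_j$. This proves (i), because $q_n=r_n'+r_n^2$ and $L^1\subset H^{-1}$.

For (ii), choose $\kappa$ large depending on $j$ and $\epsilon$, and use Chebyshev's inequality. Outside a set of times of measure at most $2^{-j-1}\epsilon$, the function $r_n(t)$ lies within $2^{-j}$ in $L^2(-j,j)$ of a fixed ball of $W^{1,1}(-j,j)$. These conditions for all $j\ge1$ define a relatively compact subset of $L^2_{\loc}$. Its image under $r\mapsto r'+r^2$ is relatively compact in $H^{-1}_{\loc}$.
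\end{proof}

\subsection{Proof of Theorems \ref{t1} and \ref{t2}}

Let $q_n(0)\to q_0$ in $\Q$, and let $d$ be a translation invariant metric of $H^{-1}_{\loc}$. We claim that $q_n$ is a Cauchy sequence in measure on $[-T,T]$. Otherwise there are $\epsilon>0$ and $n_j,n_j'\to\infty$ such that $d(q_{n_j}(t),q_{n_j'}(t))>\epsilon$ on a set of measure greater than $2\epsilon$. By (ii) of Lemma \ref{l7} this set contains a time $t_j$ at which both potentials lie in $\mathcal K$. Along a subsequence, $t_j\to t$ and the two potentials converge to different limits. By Lemma \ref{l3} and Proposition \ref{p3}, however, both limits are given by (\ref{rec}) with the same $w(t)$. This proves the claim.

By (i) of Lemma \ref{l7}, $q_n$ then converges in $L^1_{\loc}(\R;H^{-1}_{\loc})$ to some $q$. Interlacing two sequences shows that $q$ and $w$ depend only on $q_0$. A subsequence of $q_n(t)$ converges to $q(t)$ for almost every $t$, and to $q_0$ for $t=0$. Thus Proposition \ref{p3} and Lemma \ref{l3} prove Theorem \ref{t2}.

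To construct an approximating sequence, note that convergence in $\Q$ is given by a metric on each bounded subset of $H^{-1}_{\ul}$. The functions $q^N=\sum_{N'\le N}\Delta_{N'}q_0$ converge to $q_0$ in $\Q$, since the series $S_A(q_0)$ converge. Each $q^N$ is smooth and bounded, so $\chi(x/R)q^N\to q^N$ in $\Q$ as $R\to\infty$. All these functions have norm at most an absolute constant times $\|q_0\|_{H^{-1}_{\ul}}$. A diagonal sequence consists of $C_0^\infty$ functions, which generate regular solutions.

Finally let $q_0^{(j)}\to q_0$ in $\Q$. By what has been proved, there are regular solutions $q_j$, with data bounded in $H^{-1}_{\ul}$, such that $q_j(0)$ is within $1/j$ of $q_0^{(j)}$ and $q_j$ is within $1/j$ of $Kq_0^{(j)}$ in the respective metrics. Then $q_j(0)\to q_0$ in $\Q$, so $q_j\to Kq_0$ and $Kq_0^{(j)}\to Kq_0$. \rule{0.5em}{0.5em}

\section{Proof of Theorem \ref{t3}}

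We send many weak and fast wave packets through $q_*$, and show that together they translate it. Set $\mathcal N_n=\{2^j;\ n<j\le n+n^3\}$ and
\[
v_n(x)=\frac1n\sum_{N\in\mathcal N_n}\chi\Big(\frac{nx}{N^2}-5\Big)\cos2Nx,\qquad q_n(0)=q_*(0)+v_n'.
\]
The terms have disjoint supports, so $\|v_n'\|_{H^{-1}_{\ul}}=O(1/n)$. Writing $\cos2Nx=(\sin2Nx)'/(2N)$ in each term, we see
\[
S_A(v_n')\le C\|v_n\|^2_{H^{-1}(\R)}\le C\sum_{N\in\mathcal N_n}\frac1{n^2}\cdot\frac{N^2}n\cdot\frac1{N^2}=C .
\]
After the Galilean transformation of \S2, Corollary \ref{c2} and Lemma \ref{l6} therefore apply to $q_n$, with $q_0=q_*(0)$. Set
\[
X_N=7N^2/n,\qquad J_N'=\{k;\ N/\sqrt2<|k|\le\sqrt2N\}\subset J_N .
\]
Below, $\sigma_X$ and $\gamma_X$ refer to $q_n(0)$.

\begin{lemma}
\label{l8}There is $c>0$ such that $\sigma_{X_N}(J_N')\ge cN^2/n^3$ for all large $n$ and all $N\in\mathcal N_n$.
\end{lemma}

\begin{proof}
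Take $z=y+iN$ with $y=N^{1/2}\ge2^{n/2}$. The function $\eta=r_n(0)-v_n$ is bounded in $L^2_{\ul}$, and $\eta'=q_*(0)-r_n(0)^2$ is bounded in $L^1_{\ul}$. Hence $R_z\eta=(\eta-R_z\eta')/(2z)=O(1/N)$ uniformly in $x$. For $5\le nx/N^2\le6$ we have
\[
R_zv_n(x)=\frac{e^{-2iNx}}{4ny}+O(1/N).
\]
So $|R_zr_n|\ge1/(8ny)$ on an interval of length $N^2/n$, and (\ref{lin}) gives $\PP[\sigma_{X_N}](z)\ge N^2/(64n^3y)$ for large $n$. The part of $\sigma_{X_N}$ outside $J_N'$ contributes at most $C(y/N)\PP[\sigma_{X_N}](N)\le Cy$ by (\ref{tot}), which is negligible. The part in $J_N'$ contributes at most $\sigma_{X_N}(J_N')/(\pi y)$.
\end{proof}

\begin{lemma}
\label{l10}For $t>0$ and $P_n=P=(t,0)$, every limit in Lemma \ref{l6} has $a>0$.
\end{lemma}

\begin{proof}
Here constants may depend on $t$ and $q_*$. By Corollary \ref{c2} and (\ref{har}), $|\mu_n|\le B\Lambda$, where $\mu_n=\mu_n(P;\cdot)$. Moreover $\mu_n=\PP[\alpha_n]$ for a signed measure with $\PP[|\alpha_n|](1)\le B$. Fix $Y\ge y_0$ with $Y^2\ge B/t$. Put $X=X_N$ if $N\in\mathcal N_n$. For the other $N$ put $X=0$, and let $\gamma_0$, $\omega_0$, $\sigma_0$ be zero.

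By (\ref{sig}) and (\ref{tot}), the function $h=\gamma_X-\re H_n(P)$ satisfies
\[
h(Y+i\xi)\le CN^2/n-11tY\xi^2+C\log\Lambda(Y+i\xi).
\]
For large $n$ this is at most $C\log\Lambda$ when $|\xi|\ge N/4$. Hence there is $N_1$, independent of $n$, such that Corollary \ref{c1} gives $h\le\omega+C\log N$ for $N\ge N_1$, $k\in J_N$ and $y\le Y/2$. That is,
\[
\mu_n\ge\PP[\sigma_X]-\omega_X-\omega-C\log N+O(y)\qquad\text{as }y\to0,\ k\in J_N .
\]
Passing to the boundary measures and using (\ref{mass}), we obtain $\alpha_n\ge\sigma_X-e_N$ on $J_N$, where $e_N$ is a positive measure of mass at most $CN\log N$.

The sets $J_N'$, $N\ge N_1$, are disjoint and cover $\{|k|>N_1\}$. So for $2\le\kappa\le2^n$, Lemma \ref{l8} gives
\begin{align*}
\frac{\pi\mu_n(\kappa)}\kappa=\int\frac{\alpha_n(d\xi)}{\kappa^2+\xi^2}
&\ge\sum_{N\in\mathcal N_n}\frac{\sigma_{X_N}(J_N')}{3N^2}-C\sum_N\frac{N\log N}{\kappa^2+N^2}-\frac C{\kappa^2}\\
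&\ge\frac c3-\frac{C\log\kappa}\kappa .
\end{align*}
Let $n\to\infty$ and then $\kappa\to\infty$.
\end{proof}

Now fix $t>0$, and suppose that $q_n(t)\to\widetilde q$ in $H^{-1}_{\loc}$ along a subsequence. By Lemma \ref{l3} and Corollary \ref{c2} we may assume that, for $\kappa=1,2$, $H_n(t,x;\kappa)$ converges to a function $\widetilde H(x;\kappa)$ whose derivative $\widetilde w>0$ is related to $\widetilde q$ by (\ref{rec}).

For each $x$, Lemma \ref{l6} gives along a further subsequence an admissible $\varphi$ and a number $b(x)$ with
\[
h_\varphi=\re\theta(t,b(x);z)+o(|z|)\qquad\text{on every ray}.
\]
By Lemma \ref{l10}, $b(0)>0$. The vectors of $q_*$ at the points $(t,b(x)\pm\delta)$ are admissible for the same $m_\pm$. Comparing $\varphi$ with them by (ii) of Proposition \ref{p1} and letting $\delta\to0$, we get
\[
\widetilde H(x;\kappa)=H_*(t,b(x);\kappa),\qquad\kappa=1,2 .
\]
Since $H_*'=w_*>0$, it follows that $b\in H^2_{\loc}$, $b'>0$ and $\widetilde w=b'w_*(t,b)$. Substitution in (\ref{rec}) gives
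\[
\widetilde q+\kappa^2=b'^2\left(q_*(t,b)+\kappa^2\right)+\ell_b'+\ell_b^2,\qquad\ell_b=-\frac{b''}{2b'} .
\]
This holds for two values of $\kappa$, so $b'=1$ and $\widetilde q=q_*(t,\cdot+b(0))$. Up to the Galilean constant, $q_*(t)$ is a non-zero Schwartz function, so it is not periodic. Hence $\widetilde q\ne q_*(t)$. \rule{0.5em}{0.5em}

\section{Appendix}

\subsection{Calculation of the conservation law}\label{app1}

We verify (\ref{cons}). Write $p=p_-(\cdot;\kappa)$. The equation (\ref{U}) reads $u'=-2Z-2r$, hence
\[
r=-Z-\tfrac12u',\qquad p=r+\kappa U=D-\tfrac12u',\qquad p+r=\kappa U^{-1}-u'.
\]
Inserting $q=p'+p^2-\kappa^2$ in (\ref{lax}) gives
\[
\partial_t\log\psi_-=2p^3-p''-6\kappa^2p,
\]
and the same formula holds at $\kappa=0$ with $r$ in place of $p$. Subtract the two, differentiate in $x$, and use $4(p^3-r^3)=(p-r)\left(3(p+r)^2+(p-r)^2\right)$. The result is
\[
\partial_tU=\left(U\left(\tfrac12u'^2-u''\right)+\kappa^2\left(\tfrac12U^3-3U-\tfrac32U^{-1}\right)\right)',
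\]
that is
\[
\partial_tu=-u'''+\tfrac12u'^3+6Z^2u',
\]
which is the equation of Calogero-Degasperis \cite{cd}. Since $\psi_-^2=Wge^{2H}$, the function $\Theta$ differs from $\log\psi_-+u/2$ by a constant. Therefore
\begin{align*}
\partial_t\Theta&=2p^3-p''-6\kappa^2p+\tfrac12\partial_tu\\
&=2D^3-6\kappa^2D+\tfrac32Du'^2-D''+3(Z^2+\kappa^2-D^2)u'.
\end{align*}
The last term vanishes. Adding $-\partial_t\theta=4\kappa^3$ gives (\ref{cons}).

\subsection{Harmonic functions on the half plane}\label{app2}

A non-negative harmonic function on $\HH$ has a representation $V=by+\PP[\sigma]$ with $b\ge0$ and $\sigma\ge0$. The \emph{boundary measure} $\sigma$ is the vague limit of $V(y+ik)dk$ as $y\to0$, and $V(z)=by+o(|z|)$ on every ray. Evaluating the Poisson integral at $z=N$ gives
\begin{equation}
\sigma((-2N,2N))\le5\pi NV(N). \label{mass}
\end{equation}
Let $F$ be holomorphic on $\HH$ with $\re F\ge0$ and $F(1)\in\R$. Since
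\[
\frac{|z+1|+|z-1|}{|z+1|-|z-1|}=\frac{(|z+1|+|z-1|)^2}{4y}\le\Lambda(z),
\]
the inequalities of Harnack and Schwarz give
\begin{equation}
V(z)\le\Lambda(z)V(1),\qquad\Lambda(z)^{-1}F(1)\le|F(z)|\le\Lambda(z)F(1). \label{har}
\end{equation}

\begin{lemma}
\label{l9}Let $v$ be subharmonic on $\HH$, with upper limit at most $0$ at each point of $i\R$. Assume that $v$ is bounded above for $y\ge1$, and that $v\le C(1+|z|)^C+C\log(1/y)$ for $y<1$ with some $C$. Then $v\le0$.
\end{lemma}

\begin{proof}
The function $\max(v,0)$, extended by $0$, is subharmonic on $\mathbb C$. The mean value inequality on unit discs shows that it has polynomial growth. By the Phragm\'en-Lindel\"of principle it is bounded in the strip $0\le y\le1$, hence on $\mathbb C$. So it is constant, and the constant is $0$.
\end{proof}

\end{document}
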